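\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On a Question of P. G. Dixon and the Schur--Agler radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $SA_n$ denote the largest $r$ such that the von Neumann inequality on the polydisc $\D^n$ holds for all commuting $n$-tuples of operators of norm at most $r$. We prove that
\[SA_n=n^{-1/2}\exp\big(\Theta(\sqrt{\log n})\big).\]
In particular, $SA_n$ exceeds the Bohr radius by more than any power of $\log n$. This is deduced from a two-sided estimate for the best constant $C_k(n)$ in the von Neumann inequality for $n$ commuting contractions and polynomials of degree at most $k$: with absolute constants $c,C>0$,
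\[c\sqrt n\,e^{-C(\log k+\frac{\log n}{\log k})}\le C_k(n)^{1/k}\le C\sqrt n\,e^{-c(\log k+\frac{\log n}{\log k})},\qquad 2\le k\le n.\]
Thus the exponent of growth of $C_k(n)$ in $n$, asked for by Dixon in 1976, is $k/2-\Theta(k/\log k)$. We also show that the von Neumann constant for Dirichlet polynomials of length $N$ is $\sqrt N\exp(-\Theta(\log N/\log\log N))$.
\end{abstract}

\maketitle

\section{Introduction}
Write $\C_k[Z_1,\ldots,Z_n]$ for the complex polynomials in $n$ variables of degree at most $k$, and $\|p\|_{\D^n,\infty}$ for the supremum of $|p|$ on the unit polydisc. Let $\mathscr C_n$ be the class of commuting $n$-tuples $\boldsymbol T=(T_1,\ldots,T_n)$ of Hilbert space contractions. The inequality $\|p(\boldsymbol T)\|\le\|p\|_{\D^n,\infty}$ holds for $n=1$ by von Neumann \cite{vN} and for $n=2$ by Ando \cite{Ando}. It fails for $n\ge3$ by Varopoulos \cite{V1}. According to the recent preprint \cite{Triples}, it fails for $n=3$ even up to a constant. The size of the failure is measured by
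\[C_k(n)=\sup\big\{\|p(\boldsymbol T)\|:\|p\|_{\D^n,\infty}\le1,\ p\in\C_k[Z_1,\ldots,Z_n],\ \boldsymbol T\in\mathscr C_n\big\}.\]

In degree two, Varopoulos \cite{V2} placed $\lim_nC_2(n)$ between the complex Grothendieck constant $K_G^{\C}$ and $2K_G^{\C}$, and Gupta and Ray \cite{GR} proved that the limit is strictly larger than $K_G^{\C}$. In higher degrees $C_k(n)$ is unbounded. Dixon \cite{Dixon} showed that
\begin{equation}\label{Dixon}
c_k\,n^{\frac12\lfloor\frac{k-1}2\rfloor}\le C_k(n)\le c_k'\,n^{\frac{k-2}2},
\end{equation}
and asked for the true order of growth. We call \eqref{Dixon} the Dixon inequality. Its two exponents are about $k/4$ and $k/2$. Galicer, Muro and Sevilla-Peris \cite{GMS} stated that the upper one is exact for every $k\ge3$, but their construction yields contractions only for $k=3$; see Remark \ref{Gap}. For the opposite regime, in which $n$ is fixed and $k$ grows, see \cite{Hartz}.

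The following quantity takes all the degrees into account at once.

\begin{defi}[Schur--Agler Radius]
The Schur--Agler radius $SA_n$ is the largest $r$ such that $\|p(r\boldsymbol T)\|\le\|p\|_{\D^n,\infty}$ for every polynomial $p$ and every $\boldsymbol T\in\mathscr C_n$.
\end{defi}

The name is due to Knese \cite{Knese}. This radius is at least the Bohr radius of $\D^n$, which is asymptotic to $\sqrt{(\log n)/n}$ by \cite{BPS}. Together with the upper bound of \cite{Knese}, this gives
\[c\Big(\frac{\log n}n\Big)^{1/2}\le SA_n\le C\Big(\frac{\log n}n\Big)^{1/4}.\]
We show in Theorem \ref{Radius} that neither side has the right order. For every $n\ge2$,
\begin{equation}\label{RadiusIneq}
\frac1{60\sqrt n}\,e^{\frac1{17}\sqrt{\log n}}\le SA_n\le\frac{800}{\sqrt n}\,e^{10\sqrt{\log n}}.
\end{equation}
This follows from our main estimate, which is uniform in the degree. For $2\le k\le n$,
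\begin{equation}\label{Main}
\frac{\sqrt n}{400\,k}\,n^{-\frac{21}{\log k}}\le C_k(n)^{1/k}\le20\sqrt n\,\min\Big\{\frac1{\sqrt k},\ n^{-\frac1{140\log k}}\Big\}.
\end{equation}
Hence the exponent in Dixon's question is $k/2-\Theta(k/\log k)$, and for large $k$ both exponents in \eqref{Dixon} are wrong by an unbounded amount. Here $\Theta(u)$ denotes a quantity lying between two positive absolute multiples of $u$. We do not determine the exact exponent for any individual $k\ge4$, and for small $k$ the inequality \eqref{Dixon} is better than \eqref{Main}.

The method also applies in infinitely many variables.

\begin{defi}[von Neumann Constant for Dirichlet Polynomials]
Let $\mathscr D(N)$ be the least constant such that
\[\Big\|\sum_{m\le N}a_mT_m\Big\|\le\mathscr D(N)\sup_{t\in\R}\Big|\sum_{m\le N}a_mm^{-it}\Big|\]
for all scalars $a_m$ and all contractions $T_m$ with $T_1=I$ and $T_{lm}=T_lT_m$.
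\end{defi}

The triangle inequality bounds $\mathscr D(N)$ by the Sidon constant, which equals $\sqrt N\exp\big(-(2^{-1/2}+o(1))\sqrt{\log N\log\log N}\big)$ by \cite{DFOOS}. We prove in Theorem \ref{Dirichlet} that $\mathscr D(N)$ is much smaller, namely $\sqrt N\exp(-\Theta(\log N/\log\log N))$.

In Section \ref{Upper} we prove the upper bound in \eqref{Main}, in two steps. The first replaces commuting contractions by contractions acting on different factors of a tensor product. It proceeds by $\lceil\log_2k\rceil$ successive halvings, which is where $\log k$ comes from. The second step saves a fixed proportion of the exponent for such contractions, by studying high tensor powers of a multilinear form. A Hilbertian estimate for tensor powers appears in \cite{Conj}. We do not use it: the Euclidean norm of a form may be attained on vectors with very few coordinates, and such vectors say little about the polydisc.

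In Section \ref{Lower} we prove the lower bound by compressing a tensor power of the determinant with Gaussian matrices. An estimate of Christandl, Schuch and Winter \cite{CSW} for antisymmetric tensors is essential there. Section \ref{Consequences} treats $SA_n$ and $\mathscr D(N)$.

\section{Improvement of the Upper Bound in the Dixon inequality}\label{Upper}
Put $[n]=\{1,\ldots,n\}$. Throughout this section $k\ge2$, and $A=(\!(a_{\boldsymbol i})\!)$ is a non-zero array indexed by $\boldsymbol i=(i_1,\ldots,i_k)\in[n_1]\times\cdots\times[n_k]$. We regard it both as a vector in $\bigotimes_j\C^{n_j}$ and as a $k$-linear form. Set
\[\nu=n_1\cdots n_k,\qquad\|A\|_\vee=\sup\big\{|A(z^1,\ldots,z^k)|:z^j\in\D^{n_j}\big\}.\]
The symbol $\|\cdot\|_p$ denotes the $\ell^p$ norm of the entries of an array or a matrix, and $\|\cdot\|_{S_p}$ denotes the Schatten (quasi-)norm. Parseval's identity gives $\|A\|_2\le\|A\|_\vee$.

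\begin{defi}[Partition Norm]
Let $\pi$ be a partition of $[k]$. For each block $B\in\pi$ choose a finite dimensional Hilbert space $\mathbb H_B$ and contractions $X^j_i$ on it, where $j\in B$ and $i\in[n_j]$. They need not commute. Define
\[\|A\|_\pi=\sup\Big\|\sum_{\boldsymbol i}a_{\boldsymbol i}\bigotimes_{B\in\pi}\prod_{j\in B}X^j_{i_j}\Big\|,\]
where the supremum is over all such choices and the products are taken in increasing order of $j$. When all the blocks are singletons, we write $\|A\|_\otimes$.
\end{defi}

\subsection{Reduction to tensor products of contractions}
We use two classical inequalities for the eigenvalues $\lambda_i$ and the singular values $s_i$ of square matrices, due to Weyl and to Rotfel'd respectively; see \cite[Chapters II and IV]{Bhatia}. For $f(x)=\log(1+x)$,
\begin{equation}\label{Weyl}
\sum_if(|\lambda_i(X+Y)|)\le\sum_if(s_i(X+Y))\le\sum_if(s_i(X))+\sum_if(s_i(Y)).
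\end{equation}

\begin{lemm}[Halving Lemma]\label{Halving}
Let $T^j_i$, for $j\in[k]$ and $i\in[n_j]$, be mutually commuting contractions. Put $d=\lceil\log_2k\rceil$ and $\theta=1/(2d+1)$. Then
\[\Big\|\sum_{\boldsymbol i}a_{\boldsymbol i}T^1_{i_1}\cdots T^k_{i_k}\Big\|\le4k^2\big(\sqrt\nu\,\|A\|_2\big)^{1-\theta}\|A\|_\otimes^\theta.\]
\end{lemm}

\begin{proof}
Fix unit vectors $\xi,\eta$, and put $L_{\boldsymbol i}=\langle T^1_{i_1}\cdots T^k_{i_k}\xi,\eta\rangle$. Write $[A,L]=\sum a_{\boldsymbol i}L_{\boldsymbol i}$. A subset $S\subset[k]$ turns every array into a matrix, with rows indexed by $(i_j)_{j\in S}$ and columns by $(i_j)_{j\notin S}$. By commutativity,
\[L_{\boldsymbol i}=\Big\langle\prod_{j\in S}T^j_{i_j}\,\xi,\ \prod_{j\notin S}(T^j_{i_j})^*\,\eta\Big\rangle.\]
Both vectors have norm at most one. Thus $L$ is a product of two operators whose Hilbert--Schmidt norms have product at most $\sqrt\nu$. Therefore
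\begin{equation}\label{TraceNorm}
\|L\|_{S_1}\le\sqrt\nu\qquad\text{for every }S.
\end{equation}

Let $\pi_0=\{[k]\}$. Obtain $\pi_{l+1}$ from $\pi_l$ by cutting each block $B$ into the set $B'$ of its first $\lceil|B|/2\rceil$ elements and the remainder $B''$, and discarding empty sets. Then $\pi_d$ consists of singletons. Fix $\delta>0$. We claim that, for $0\le l\le d$ and all $A$,
\begin{equation}\label{Induction}
|[A,L]|\le\delta^{-2l}\|A\|_{\pi_l}+4^l\delta\sqrt\nu\,\|A\|_2.
\end{equation}
For $l=0$, compress the $T^j_i$ to the finite dimensional space spanned by the images of $\xi$ under words of length at most $k$. This gives $|[A,L]|\le\|A\|_{\pi_0}$.

Suppose \eqref{Induction} holds for some $l<d$. By the Hahn--Banach theorem $L=Z+W$, where
\[|[A,Z]|\le\delta^{-2l}\|A\|_{\pi_l}\ \text{ for all }A,\qquad\|W\|_2\le4^l\delta\sqrt\nu.\]
Let $S$ be the union of the sets $B'$ for $B\in\pi_l$, and regard all arrays as matrices accordingly. Let $\mathcal E$ be the space of arrays in the indices from $S$, with the norm given by the partition $\{B'\}$. Let $\mathcal F$ be the space of arrays in the remaining indices, with the norm given by $\{B''\}$. We need two observations.

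First, an ordered product over $B$ is the product over $B'$ times the product over $B''$. Hence $\|u\otimes v\|_{\pi_l}\le\|u\|_{\mathcal E}\|v\|_{\mathcal F}$. So the transpose $Z^{\rm t}:\mathcal E\to\mathcal F^*$ has norm at most $\delta^{-2l}$.

Second, the unit ball of the dual of a partition norm is the closed absolutely convex hull of the arrays of matrix coefficients, between unit vectors, of the operators in its definition. The tensor product of such an array for $\{B'\}$ with one for $\{B''\}$ is such an array for $\pi_{l+1}$. So $A:\mathcal F^*\to\mathcal E$ has norm at most $\|A\|_{\pi_{l+1}}$.

Consequently every eigenvalue $\lambda_i$ of $AZ^{\rm t}$ has modulus at most $\rho:=\delta^{-2l}\|A\|_{\pi_{l+1}}$. Put $h=\sqrt\nu\,\|A\|_2$. H\"older's inequality and \eqref{TraceNorm} give
\[\|AL^{\rm t}\|_{S_{2/3}}\le h,\qquad\|AW^{\rm t}\|_{S_1}\le4^l\delta h.\]
We have $x\le\frac32f(x)$ on $[0,1]$, and $f(x)\le\min\{x,x^{2/3}\}$ on $[0,\infty)$. Applying \eqref{Weyl} with $X=AL^{\rm t}/\rho$ and $Y=-AW^{\rm t}/\rho$, we get
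\[|[A,Z]|=|\tr AZ^{\rm t}|\le\tfrac32\rho\sum_if(|\lambda_i|/\rho)\le\tfrac32\big(\rho^{1/3}h^{2/3}+4^l\delta h\big).\]
Also $|[A,W]|\le4^l\delta h$, and $\rho^{1/3}h^{2/3}\le\frac13\delta^{-2}\rho+\frac23\delta h$. Therefore
\[|[A,L]|\le\tfrac12\delta^{-2}\rho+\big(1+\tfrac52\,4^l\big)\delta h,\]
which implies \eqref{Induction} for $l+1$.

Finally take $l=d$ and $\delta=(\|A\|_\otimes/h)^\theta$, and note that $1+4^d\le4k^2$.
\end{proof}

\subsection{Tensor products of contractions}
The next lemma is a multilinear form of the fact that the complex positive Grothendieck constant is at most $4/\pi$; see \cite{Pisier}. We recall the usual proof.

\begin{lemm}\label{Positive}
Suppose $A$ is real, and $\sigma_j$ is a non-negative definite $n_j\times n_j$ matrix with diagonal entries at most $d_j$, for $j\in[k]$. Then
\[\big\langle(\sigma_1\otimes\cdots\otimes\sigma_k)A,A\big\rangle\le(4/\pi)^kd_1\cdots d_k\|A\|_\vee^2.\]
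\end{lemm}

\begin{proof}
By scaling and adding non-negative diagonal matrices, we may assume that all diagonal entries, and all $d_j$, equal one. Let $g^j$ be independent circular complex Gaussian vectors with covariances $\sigma_j$, and put $z^j_i=g^j_i/|g^j_i|$. Then $\E z^j(g^j)^*=\frac{\sqrt\pi}2\sigma_j$. Since the covariance of $z^j-\frac{\sqrt\pi}2g^j$ is non-negative, $\sigma_j\le\frac4\pi\E z^j(z^j)^*$. The left hand side is thus at most $(4/\pi)^k\,\E|A(z^1,\ldots,z^k)|^2$.
\end{proof}

We now pass to $N$ copies of the index sets. The elements of $[N]$ are called sites. Put
\[R_j=n_j^{2/7}.\]
The following notion is borrowed from work on sunflowers \cite{ALWZ}.

\begin{defi}[Spread Set]
For a non-empty set $E\subset[n_j]^N$, let $F(E)$ be the set of sites at which all the elements of $E$ agree. We call $E$ spread if, for every $C\subset[N]\setminus F(E)$ and $b\in[n_j]^C$, at most $R_j^{-|C|}|E|$ elements of $E$ agree with $b$ on $C$. A spread vector is a function $x$ on $[n_j]^N$ with $|x|=|E|^{-1/2}1_E$ for a spread set $E$. For any non-zero function $x$ on $[n_j]^N$, we put $F(x)=F(\operatorname{supp}x)$.
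\end{defi}

Let $x_j$ be a unit vector in $\ell^2([n_j]^N)=(\C^{n_j})^{\otimes N}$, for $j\in[k]$. The vector $\xi=x_1\otimes\cdots\otimes x_k$ belongs to $(\bigotimes_j\C^{n_j})^{\otimes N}$, which has one tensor factor for each site. Let $M=\langle\,\cdot\,,A\rangle A$ be the rank one operator on $\bigotimes_j\C^{n_j}$ determined by $A$, and let $M^{(s)}$ be its copy acting at the site $s$. For $S\subset[N]$ and $s\in[N]$, define
\begin{equation}\label{Qdef}
Q_S=\Big\langle\prod_{s\in S}M^{(s)}\xi,\xi\Big\rangle,\qquad\kappa_s=(8/\pi)^k\prod_{j\,:\,s\notin F(x_j)}R_j^{-1}.
\end{equation}

\begin{lemm}[Weak Coupling Lemma]\label{Coupling}
Suppose $A$ is real and $\|A\|_\vee=1$. There is $t>0$, depending only on $A$, such that for every $N$ and all spread vectors $x_1,\ldots,x_k$,
\[\sum_{S\subset[N]}Q_S\prod_{s\in S}\frac t{\kappa_s}\le e^{2tN}.\]
\end{lemm}

\begin{proof}
Put $M_s=M^{(s)}/\kappa_s$. The left hand side is the polynomial
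\[\Phi(t)=\Big\langle\prod_{s=1}^N(I+tM_s)\,\xi,\xi\Big\rangle,\]
and $\Phi(0)=1$. It suffices to show that $\Phi'\le2N\Phi$ on an interval $[0,t_0]$ depending only on $A$. Note that the $\kappa_s$ belong to a finite set depending only on $A$. In particular $\|M_s\|\le H$ for a constant $H$ depending only on $A$.

We first write $I+tM_s$ as an average of tensor products of positive matrices. Since $M$ is self-adjoint, it is a finite sum of tensor products of self-adjoint matrices. So $M=\E(h_1\otimes\cdots\otimes h_k)$, where $(h_1,\ldots,h_k)$ is a random tuple of self-adjoint matrices taking finitely many values. Independently, choose signs $\epsilon_1,\ldots,\epsilon_k$ uniformly, subject to $\epsilon_1\cdots\epsilon_k=1$. Every proper non-empty subproduct of these signs has mean zero. For small $t$ put
\[K_{js}=\big(I+(t/\kappa_s)^{1/k}\epsilon_jh_j\big)^{1/2},\qquad K_s=K_{1s}\otimes\cdots\otimes K_{ks},\]
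using independent copies of $(h_j)$ and $(\epsilon_j)$ at different sites. Then $\E K_s^2=I+tM_s$.

Let $\delta>0$. Since $K_{js}\to I$ uniformly as $t\to0$, there is $t_0=t_0(A,\delta)>0$ such that, for $t\le t_0$ and every outcome,
\begin{equation}\label{Close}
K_s^{-1}M_sK_s^{-1}\le M_s+\delta I,\qquad e^{-\delta}P\le K_{js}PK_{js}\le e^\delta P\quad\text{if }I\le P\le2I.
\end{equation}
Put $\tilde x_j=(\bigotimes_sK_{js})x_j$ and $\tilde\xi=\bigotimes_j\tilde x_j$. Let $\sigma_{js}$ be the reduced density matrix of $\tilde x_j/\|\tilde x_j\|_2$ at the site $s$. By independence, $\Phi(t)=\E\|\tilde\xi\|_2^2$ and
\begin{equation}\label{Derivative}
\Phi'(t)=\E\sum_s\big\langle K_s^{-1}M_sK_s^{-1}\tilde\xi,\tilde\xi\big\rangle\le\E\Big[\|\tilde\xi\|_2^2\sum_s\Big(\delta+\tr\big(M_s\bigotimes\nolimits_j\sigma_{js}\big)\Big)\Big].
\end{equation}

Fix an outcome and an index $j$. Let $J_j$ be the set of sites $s\notin F(x_j)$ such that $\sigma_{js}$ has a diagonal entry greater than $2/R_j$. For $s\in J_j$, let $P_s$ be the projection, at the site $s$, onto a coordinate vector giving such an entry. Put $P=\prod_{s\in J_j}(I+P_s)=2^{\sum P_s}$. Jensen's inequality and \eqref{Close} give
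\[\langle P\tilde x_j,\tilde x_j\rangle\ge4^{|J_j|/R_j}\|\tilde x_j\|_2^2\ge4^{|J_j|/R_j}e^{-\delta N}.\]
In the other direction, use \eqref{Close}, expand the product and recall that $x_j$ is spread:
\[\langle P\tilde x_j,\tilde x_j\rangle\le e^{\delta N}\langle Px_j,x_j\rangle\le e^{\delta N}(1+R_j^{-1})^{|J_j|}.\]
Hence $|J_j|\le2\delta R_jN/(\log4-1)\le6\delta R_jN$.

If $s$ lies in none of the sets $J_j$, then $\tr(M_s\bigotimes_j\sigma_{js})\le1$. Indeed, Lemma \ref{Positive} applies with $d_j=1$ when $s\in F(x_j)$, and with $d_j=2/R_j$ otherwise. At the remaining sites this trace is at most $H$. Now \eqref{Derivative} gives
\[\Phi'(t)\le N\Big(1+\delta+6\delta H\sum_jR_j\Big)\Phi(t),\]
and it remains to choose $\delta$ small enough.
\end{proof}

The triangle inequality gives $\|A\|_\otimes\le\nu^{1/2}\|A\|_\vee$. What matters in the next lemma is that the saving in the exponent does not depend on $k$.

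\begin{lemm}\label{Tensor}
For every array $A$, we have $\|A\|_\otimes\le2^k\,\nu^{13/28}\|A\|_\vee$.
\end{lemm}

\begin{proof}
Suppose first that $A$ is real and $\|A\|_\vee=1$. For functions $x_j$ on $[n_j]^N$, put
\[A^N(x_1,\ldots,x_k)=\sum_{\omega_1,\ldots,\omega_k}\ \prod_{s=1}^Na_{\omega_1(s)\ldots\omega_k(s)}\prod_{j=1}^kx_j(\omega_j),\]
and define
\[w_j(x)=\|x\|_4\,R_j^{-\frac34|F(x)|},\qquad\Lambda_N=\sup_{x_j\ne0}\frac{|A^N(x_1,\ldots,x_k)|}{w_1(x_1)\cdots w_k(x_k)}.\]
We have $\Lambda_0=1$. Since $\|A\|_2\le1$, we also have $0<\Lambda_N\le\prod_j(n_jR_j^3)^{N/4}$. As $w_j(x\otimes y)=w_j(x)w_j(y)$, the sequence $\Lambda_N$ is supermultiplicative. Thus
\[\lambda:=\lim_N\Lambda_N^{1/N}=\sup_N\Lambda_N^{1/N}\in(0,\infty).\]

\textbf{Step 1: $\|A\|_\otimes\le\nu^{1/4}\lambda$.} Let $Y=\sum a_{\boldsymbol i}\bigotimes_jX^j_{i_j}$, where the $X^j_i$ are contractions on a finite dimensional space $\mathbb H_j$. As $A$ is real, $\tr(Y^*Y)^N=A^{2N}(x_1,\ldots,x_k)$ with
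\[x_j(\omega)=\tr\big((X^j_{\omega(1)})^*X^j_{\omega(2)}\cdots(X^j_{\omega(2N-1)})^*X^j_{\omega(2N)}\big).\]
Here $\|x_j\|_4\le n_j^{N/2}\dim\mathbb H_j$. So $\|Y\|^{2N}\le\lambda^{2N}\nu^{N/2}\prod_j\dim\mathbb H_j$, and we let $N\to\infty$.

\textbf{Step 2: $\Lambda_N$ is almost attained on spread vectors.} Let $\varphi(x)=\sum_\omega\varphi_\omega x(\omega)$ be a non-zero linear functional on the functions on $[n_j]^N$. Choose a non-empty set $E$ which maximizes
\[\gamma(E)=\big(|E|\,R_j^{|F(E)|}\big)^{3/4}\min_{\omega\in E}|\varphi_\omega|.\]
Suppose $E'\subset E$ is non-empty and its elements agree on a set $C$ disjoint from $F(E)$. Then $\gamma(E')\le\gamma(E)$ gives $|E'|R_j^{|C|}\le|E|$. Thus $E$ is spread. With a suitable choice of phases, there is a spread vector $y$ supported on $E$ with $|\varphi(y)|\ge\gamma(E)w_j(y)$.

Now let $x\ne0$ be arbitrary. By the maximality of $E$, the $l$-th largest of the numbers $|\varphi_\omega|$, $\omega\in\operatorname{supp}x$, is at most $\gamma(E)\big(l\,R_j^{|F(x)|}\big)^{-3/4}$. H\"older's inequality yields
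\[|\varphi(x)|\le(1+N\log n_j)\,\gamma(E)\,w_j(x).\]

Start with vectors attaining at least $\Lambda_N/2$, and apply this to each of the $k$ arguments of $A^N$ in turn. We obtain spread vectors $x_1,\ldots,x_k$ such that
\begin{equation}\label{Almost}
|A^N(x_1,\ldots,x_k)|\ge\varepsilon_N\lambda^N\prod_jw_j(x_j),\qquad\varepsilon_N=\frac{\Lambda_N\lambda^{-N}}{2\prod_j(1+N\log n_j)}.
\end{equation}
Note that $\varepsilon_N^{1/N}\to1$. Let $Q_S$ and $\kappa_s$ be given by \eqref{Qdef} for these vectors.

\textbf{Step 3: a lower bound for every $Q_S$.} Fix $S\subset[N]$, and put $f_j=|S\cap F(x_j)|$ and $u_j=|S|-f_j$. Regard $x_j$ as a matrix $X_j$ with rows indexed by $[n_j]^S$ and columns by $[n_j]^{[N]\setminus S}$. Put
\[\rho_j=X_jX_j^*,\qquad\Gamma_j=X_j^*X_j,\qquad G_j=\Gamma_j^{3/4}.\]
By polar decomposition, $X_j=\rho_j^{1/8}Y_j$ with $Y_j^*Y_j=G_j$. Let $\alpha$ and $\beta$ be the tensor powers of $A$ over $S$ and over $[N]\setminus S$, respectively. They are real, and $\|\alpha\|_2\le1$. Writing $\rho=\bigotimes_j\rho_j$, we have $Q_S=\langle\rho\alpha,\alpha\rangle$. Jensen's inequality then gives $\|\rho^{1/8}\alpha\|_2\le Q_S^{1/8}$. Regard $G_j$ as a function on $[n_j]^{2(N-|S|)}$. By the Cauchy--Schwarz inequality,
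\begin{align}
|A^N(x_1,\ldots,x_k)|&=\big|\big\langle({\textstyle\bigotimes_j}Y_j)\beta,\rho^{1/8}\alpha\big\rangle\big|\notag\\
&\le Q_S^{1/8}\,A^{2(N-|S|)}(G_1,\ldots,G_k)^{1/2}\le Q_S^{1/8}\lambda^{N-|S|}\prod_jw_j(G_j)^{1/2}.\label{Reflection}
\end{align}

To estimate $w_j(G_j)$, consider the analytic function $z\mapsto\Gamma_j^{(1+z)/2}$ on the strip $0\le\Re z\le1$. On $\Re z=0$ its $\ell^2$ norm is $(\tr\Gamma_j)^{1/2}=1$. On $\Re z=1$ it has the form $\Gamma_j^{1/2}U\Gamma_j^{1/2}$ with $U$ a contraction, so its entries are bounded by the largest diagonal entry of $\Gamma_j$. Each column of $X_j$ has at most $n_j^{u_j}$ non-zero entries. Hence this diagonal entry is at most $n_j^{u_j}/|\operatorname{supp}x_j|=n_j^{u_j}\|x_j\|_4^4$. Complex interpolation at $z=1/2$ gives
\[\|G_j\|_4\le n_j^{u_j/2}\|x_j\|_4^2.\]
Moreover, $G_j$ is supported on pairs of indices of non-zero columns of $X_j$. So $|F(G_j)|\ge2(|F(x_j)|-f_j)$, and
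\[w_j(G_j)^{1/2}\le w_j(x_j)\,n_j^{u_j/4}R_j^{3f_j/4}.\]
Insert this in \eqref{Reflection} and compare with \eqref{Almost}. Since $n_j^2=R_j^7$, we get
\[Q_S\ge\varepsilon_N^8\lambda^{8|S|}\prod_jR_j^{-7u_j-6f_j}=\varepsilon_N^8\,\mu^{|S|}\prod_{s\in S}\kappa_s,\qquad\mu:=\lambda^8(\pi/8)^k\nu^{-12/7}.\]

\textbf{Step 4: conclusion.} Summing over $S$ and using Lemma \ref{Coupling}, we obtain
\[\varepsilon_N^8(1+t\mu)^N\le e^{2tN}.\]
The proof of that lemma gives this for all $t\in(0,t_0]$, with $t_0$ independent of $N$. Take $N$-th roots, let $N\to\infty$ and then let $t\to0$. It follows that $\mu\le2$. By Step 1,
\[\|A\|_\otimes\le2^{1/8}(8/\pi)^{k/8}\nu^{\frac14+\frac3{14}}=2^{1/8}(8/\pi)^{k/8}\nu^{13/28}.\]
For a complex array, apply this to the real and imaginary parts, whose $\vee$-norms are at most $\|A\|_\vee$. Since $2^{9/8}(8/\pi)^{k/8}\le2^k$ for $k\ge2$, the lemma follows.
\end{proof}

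\subsection{The upper bound}
We now combine Lemma \ref{Halving} and Lemma \ref{Tensor}.

\begin{thm}\label{Multilinear}
For mutually commuting contractions $T^j_i$, where $j\in[k]$ and $i\in[n_j]$,
\[\Big\|\sum_{\boldsymbol i}a_{\boldsymbol i}T^1_{i_1}\cdots T^k_{i_k}\Big\|\le6^k\,(n_1\cdots n_k)^{\frac12-\frac1{140\log k}}\,\|A\|_\vee.\]
\end{thm}

\begin{proof}
The two lemmas and the inequality $\|A\|_2\le\|A\|_\vee$ bound the left hand side by $4k^22^{k\theta}\nu^{1/2-\theta/28}\|A\|_\vee$. For $k\ge2$ we have $4k^2\le4^k$ and $3\le2\lceil\log_2k\rceil+1\le5\log k$.
\end{proof}

\begin{coro}\label{UpperBound}
The upper bound in \eqref{Main} holds for $2\le k\le n$. For $k>n$, we have $C_k(n)^{1/k}\le\sqrt{2e}$.
\end{coro}

\begin{proof}
Let $p\in\C_k[Z_1,\ldots,Z_n]$ with $\|p\|_{\D^n,\infty}\le1$. Its coefficients have $\ell^2$ norm at most one, and their number is $\binom{n+k}k\le(e(n+k)/k)^k$. So $C_k(n)^{1/k}\le\sqrt{e(n+k)/k}$. This proves the last assertion, and gives $C_k(n)^{1/k}\le20\sqrt{n/k}$ for $k\le n$.

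Next, the homogeneous polynomial $z_0^kp(z/z_0)$ has supremum norm at most one on $\D^{n+1}$, and its value at $(I,\boldsymbol T)$ is $p(\boldsymbol T)$. By the polarization formula, its symmetric $k$-linear form $A$ satisfies $\|A\|_\vee\le k^k/k!\le e^k$. Theorem \ref{Multilinear} gives
\[C_k(n)^{1/k}\le6e\,(n+1)^{\frac12-\frac1{140\log k}}\le20\,n^{\frac12-\frac1{140\log k}},\]
because $6e\sqrt{3/2}<20$.
\end{proof}

\begin{rema}\label{Gap}
For $k\ge1000$, Corollary \ref{UpperBound} contradicts the assertion in \cite[Theorem 1.1]{GMS} that the order of growth is $n^{(k-2)/2}$. We refer to the arXiv version. The operator $T_l$ constructed there sends a basis vector $e(j_1,\ldots,j_{k-2})$ to $\pm f_i$ whenever $\{i,l,j_1,\ldots,j_{k-2}\}$ is a block of a partial Steiner system with about $n^{k-1}/k!$ blocks. Some pair $\{i,l\}$ lies in at least $c_kn^{k-3}$ blocks. Hence $\|T_l\|^2\ge c_kn^{k-3}$, and $T_l$ is not a contraction when $k\ge4$ and $n$ is large.
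\end{rema}

\section{Determinant type examples and the constant \texorpdfstring{$C_k(n)$}{Ck(n)}}\label{Lower}
In this section we show that the saving in Theorem \ref{Multilinear} has the best possible order. Fix $k\ge2$ and a positive even integer $r$, and put $V=(\R^k)^{\otimes r}$. Let $\Lambda^b$ be the antisymmetric subspace of $(\R^k)^{\otimes b}$. After reordering the factors, $(\Lambda^b)^{\otimes r}$ is a subspace of $V^{\otimes b}$. Let $\Pi_b$ be the orthogonal projection onto it, and define
\[\eta_b=\sup\big\{\|\Pi_b(v_1\otimes\cdots\otimes v_b)\|_2:v_j\in V,\ \|v_j\|_2\le1\big\},\qquad\eta_0=1.\]
The first lemma is due to Christandl, Schuch and Winter \cite{CSW}. We include a short proof.

\begin{lemm}\label{Antisymmetric}
Let $\psi$ be a unit vector in $(\Lambda^2)^{\otimes N}$. Let $X$ be its matrix, with rows indexed by the first members of the $N$ pairs of indices and columns by the second members. Then $\|X\|^4\le\tr(XX^{\rm t})^2\le(3/4)^N$.
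\end{lemm}

\begin{proof}
The symmetric group on four letters acts on $(\R^k)^{\otimes4}$. Let $U$ and $W$ be the compressions of $(13)$ and $(13)(24)$ to $\Lambda^2\otimes\Lambda^2$. This space splits into components of types $(1,1,1,1)$, $(2,2)$ and $(2,1,1)$, on which the sum of the six transpositions acts as $-6$, $0$ and $-2$. The transpositions $(12)$ and $(34)$ act as $-1$, and each of the other four compresses to $U$. So $U$ acts on the three components as $-1$, $1/2$ and $0$. The isometry $W$ preserves the components and is the identity on the first. Hence $\|U+W/4\|\le3/4$.

Now expand $\langle(U+W/4)^{\otimes N}(\psi\otimes\psi),\psi\otimes\psi\rangle$. Each term is a positive multiple of the trace of the square of a reduced density matrix of $\psi$, so it is non-negative. The term coming from $U^{\otimes N}$ is $\tr(XX^{\rm t})^2$.
\end{proof}

\begin{lemm}\label{Overlap}
We have $\eta_{a+b}\le\eta_a\eta_b$ and $\eta_{2^l}\le(3/4)^{2^llr/8}$.
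\end{lemm}

\begin{proof}
The first assertion follows from $\Pi_{a+b}=\Pi_{a+b}(\Pi_a\otimes\Pi_b)$. Pairing the $i$-th factor of $V^{\otimes2b}$ with the $(b+i)$-th, we see that $(\Lambda^{2b})^{\otimes r}\subset(\Lambda^2)^{\otimes br}$. By Lemma \ref{Antisymmetric},
\[\|\Pi_{2b}(u\otimes v)\|_2\le(3/4)^{br/4}\|u\|_2\|v\|_2,\qquad u,v\in V^{\otimes b}.\]
Thus $\eta_{2b}\le(3/4)^{br/4}\eta_b^2$, and the second assertion follows by induction on $l$.
\end{proof}

\begin{defi}[Exterior Operator]
Let $\mathbb H$ be the $r$-th tensor power of the exterior algebra of $\C^k$, in which the wedge products of distinct standard basis vectors form an orthonormal basis. For $v\in V$, define $T(v)$ on $\mathbb H$ by linearity from
\[T(v_1\otimes\cdots\otimes v_r)=(v_1\wedge\cdot\,)\otimes\cdots\otimes(v_r\wedge\cdot\,).\]
\end{defi}

Since $r$ is even, all these operators commute. If $v$ is a standard basis vector of $V$, then $T(v)$ is a contraction. For $v^1,\ldots,v^k\in V$,
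\begin{equation}\label{Determinant}
T(v^1)\cdots T(v^k)\,1=D(v^1,\ldots,v^k)\,(e_1\wedge\cdots\wedge e_k)^{\otimes r},
\end{equation}
where the $k$-linear form $D$ is the $r$-th tensor power of the determinant. As a tensor, $D$ belongs to $(\Lambda^k)^{\otimes r}$, and $\|D\|_2=(k!)^{r/2}\ge(k/e)^{kr/2}$.

We need two standard Gaussian estimates. The first is the Chevet--Gordon inequality \cite{Gordon}. If $G$ is a standard real Gaussian matrix with $m$ rows, $g$ is a standard Gaussian vector and $\Omega$ is a bounded set, then
\begin{equation}\label{Chevet}
\E\sup_{y\in\Omega}\|Gy\|_2\le\sqrt m\,\sup_{y\in\Omega}\|y\|_2+\E\sup_{y\in\Omega}|\langle g,y\rangle|.
\end{equation}
The second is \cite[Theorem 4.1.1]{Tropp}. For $q\times q$ matrices $B_a$ and independent standard real Gaussian variables $g_a$,
\begin{equation}\label{Series}
\E\Big\|\sum_ag_aB_a\Big\|\le\sqrt{2\log(2q)}\,\max\Big\{\Big\|\sum_aB_a^*B_a\Big\|,\Big\|\sum_aB_aB_a^*\Big\|\Big\}^{1/2}.
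\end{equation}

\begin{thm}\label{LowerBound}
For $2\le k\le n$,
\[C_k(n)^{1/k}\ge\frac{\sqrt n}{400\,k}\,n^{-21/\log k}.\]
This remains true if only homogeneous polynomials of degree $k$ are allowed in the definition of $C_k(n)$.
\end{thm}

\begin{proof}
Let $K$ be the constant for homogeneous polynomials. Put $m=\lfloor n/k\rfloor$ and $l=\lceil\frac12\log_2k\rceil$. Let $r$ be the least positive even integer with $(4/3)^{lr/4}\ge m$, so that
\begin{equation}\label{Choice}
r\le2+20\,\frac{\log n}{\log k}.
\end{equation}
By Lemma \ref{Overlap}, the sequence $m^{b/2}\eta_b$ is submultiplicative and is at most one at $b=2^l$. Since $\eta_b\le1$ and $2^l<2\sqrt k$, we get
\begin{equation}\label{Eta}
m^{b/2}\eta_b\le m^{\sqrt k}\qquad(0\le b\le k).
\end{equation}

Let $g^j_i$, for $j\in[k]$ and $i\in[m]$, be independent standard Gaussian vectors in $V$. Put
\[a_{\boldsymbol i}=D(g^1_{i_1},\ldots,g^k_{i_k}),\qquad\tau=\max_{j,i}\|T(g^j_i)\|.\]
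The form $A$ is a homogeneous polynomial of degree $k$ in $km\le n$ variables. Evaluating it at the commuting contractions $T(g^j_i)/\tau$ and using \eqref{Determinant}, we obtain
\begin{equation}\label{Test}
\|A\|_2^2\le K\,\tau^k\|A\|_\vee.
\end{equation}
We estimate the three random quantities in turn.

Let $\|\cdot\|_\epsilon$ denote the norm of a real multilinear form on real Euclidean spaces. Splitting the arguments into real and imaginary parts gives $\|A\|_\vee\le2^km^{k/2}\|A\|_\epsilon$. Apply \eqref{Chevet} in each of the $k$ arguments successively, conditionally on the other Gaussian vectors. Each application either frees that argument of $D$, at the cost of a factor $\sqrt m$, or fills it with a single Gaussian vector. Thus
\[\E\|A\|_\epsilon\le\sum_{J\subset[k]}m^{|J|/2}\,\E\|D_J\|_\epsilon,\]
where $D_J$ is obtained from $D$ by filling the arguments outside $J$ with independent standard Gaussian vectors. We have $D_J\in(\Lambda^{|J|})^{\otimes r}$ and $\E\|D_J\|_2^2=\|D\|_2^2$. So $\E\|D_J\|_\epsilon\le\eta_{|J|}\|D\|_2$, and \eqref{Eta} gives
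\begin{equation}\label{Sup}
\E\|A\|_\vee\le4^km^{k/2+\sqrt k}\|D\|_2.
\end{equation}

Next, apply \eqref{Series} to the direct sum of the operators $T(g^j_i)$. Here $q=km2^{kr}$, so $\log(2q)\le2kr$ by the choice of $r$. The maximum in \eqref{Series} is at most $\dim V=k^r$. Hence
\begin{equation}\label{Tau}
\E\tau\le2\sqrt{kr}\,k^{r/2}\le2\sqrt k\,(ek)^{r/2}.
\end{equation}

Finally, a standard real Gaussian variable $g$ satisfies $\E\log g^2=-1.27\ldots>-\log4$. By diagonalization and the concavity of the logarithm, every non-negative quadratic form $Q$ in standard Gaussian variables satisfies $\E\log Q\ge\log\E Q-\log4$. Now $\|A\|_2^2$ is such a form in each family $(g^j_i)_{i\in[m]}$ separately. Integrating out the $k$ families successively, we get
\begin{equation}\label{Log}
\E\log\|A\|_2^2\ge\log\big(4^{-k}m^k\|D\|_2^2\big).
\end{equation}

Take logarithms and expectations in \eqref{Test}. Jensen's inequality and \eqref{Sup}--\eqref{Log} yield
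\[K^{1/k}\ge\frac{m^{1/2-1/\sqrt k}\,(k/e)^{r/2}}{32\sqrt k\,(ek)^{r/2}}=\frac{m^{1/2-1/\sqrt k}\,e^{-r}}{32\sqrt k}.\]
It remains to use \eqref{Choice}, together with $n/(2k)\le m\le n$, $\log k\le\sqrt k$ and $32\sqrt2\,e^2<400$.
\end{proof}

\section{The Schur--Agler radius and Dirichlet polynomials}\label{Consequences}
Since the constants in \eqref{Main} do not depend on $k$, we may optimize over the degree.

\begin{thm}\label{Radius}
The inequality \eqref{RadiusIneq} holds for every $n\ge2$.
\end{thm}

\begin{proof}
For $k\ge2$, the larger of $\frac12\log k$ and $\frac{\log n}{140\log k}$ is at least their geometric mean $\sqrt{(\log n)/280}$. Put $B=20\sqrt n\,e^{-\frac1{17}\sqrt{\log n}}$, and note that $B\ge20$. By Corollary \ref{UpperBound} and the elementary identity $C_1(n)=1$, we have $C_k(n)\le B^k$ for all $k\ge1$.

Suppose $\|p\|_{\D^n,\infty}\le1$, and let $p=\sum_kp_k$ be the homogeneous expansion of $p$. Wiener's inequality, applied to the functions $\zeta\mapsto p(\zeta z)$, gives $\|p_k\|_{\D^n,\infty}\le1-|p_0|^2$ for $k\ge1$. Hence, for $\boldsymbol T\in\mathscr C_n$,
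\[\big\|p\big(\boldsymbol T/(3B)\big)\big\|\le|p_0|+(1-|p_0|^2)\sum_{k\ge1}3^{-k}\le1.\]
Thus $SA_n\ge1/(3B)$, which is the lower bound.

Since $SA_n\le1$, the upper bound is trivial if $\log n\le25$. Otherwise $k=\lceil e^{5\sqrt{\log n}}\rceil$ is at most $n$. For a homogeneous polynomial $p$ of degree $k$, we have $\|p(\boldsymbol T)\|\le SA_n^{-k}\|p\|_{\D^n,\infty}$. So Theorem \ref{LowerBound} gives
\[SA_n\le\frac{400\,k}{\sqrt n}\,n^{21/\log k}\le\frac{800}{\sqrt n}\,e^{(5+21/5)\sqrt{\log n}}.\qedhere\]
\end{proof}

\begin{thm}\label{Dirichlet}
There are absolute constants $c,C>0$ such that, for all large $N$,
\[\sqrt N\exp\Big(-C\frac{\log N}{\log\log N}\Big)\le\mathscr D(N)\le\sqrt N\exp\Big(-c\frac{\log N}{\log\log N}\Big).\]
\end{thm}

\begin{proof}
We use Bohr's correspondence, which replaces $q^{-it}$ by a variable $z_q$ for each prime $q$. By Kronecker's theorem it preserves supremum norms. A family $(T_m)$ as in the definition of $\mathscr D(N)$ is the same thing as a family of commuting contractions indexed by the primes.

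For the lower bound, put $k=\lfloor\log N/(\log\log N)^2\rfloor$, and let $n$ be the number of primes not exceeding $N^{1/k}$. For large $N$, the prime number theorem gives $k\le N^{1/k}/k\le n\le N^{1/k}$. A polynomial of degree $k$ in the corresponding $n$ variables comes from a Dirichlet polynomial of length at most $N$. By Theorem \ref{LowerBound},
\[\mathscr D(N)\ge C_k(n)\ge\sqrt N\,(400\,k^{3/2})^{-k}N^{-21/\log k}.\]
Both $k\log k$ and $\log N/\log k$ are $O(\log N/\log\log N)$, as required.

For the upper bound, let $\sum_{m\le N}a_mm^{-it}$ have supremum norm at most one, so that $\sum|a_m|^2\le1$. Put $k_0=\log N/(1000\log\log N)$, and let $\Omega(m)$ count the prime factors of $m$ with multiplicity. By Mertens' theorem, the number of $m\le N$ with $\Omega(m)>k_0$ is at most
\[\Big(\frac23\Big)^{k_0}\sum_{m\le N}\Big(\frac32\Big)^{\Omega(m)}\frac Nm\le\Big(\frac23\Big)^{k_0}N\prod_{q\le N}\Big(1-\frac3{2q}\Big)^{-1}\le\Big(\frac23\Big)^{k_0}N(\log N)^{O(1)}.\]
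By the Cauchy--Schwarz inequality, the contribution of these $m$ satisfies the required bound.

We sort the other integers by type. The type of $m$ is the sequence $(k_l)_{l\ge1}$, where $k_l$ is the number of prime factors of $m$ in $[2^l,2^{l+1})$, counted with multiplicity. Since $\sum_ll\,k_l\le\log_2N$, the usual bound for the partition function shows that there are $e^{O(\sqrt{\log N})}$ types.

Fix a type with $k=\sum_lk_l\le k_0$. Its part of the polynomial is extracted by averaging over rotations of the groups of variables, so it has supremum norm at most one. If $k\le1$, it contributes at most one. If $k\ge2$, polarize in each group. This gives a $k$-linear form $A$ with
\[\|A\|_\vee\le\prod_le^{k_l}=e^k,\qquad n_1\cdots n_k\le\prod_l2^{l\,k_l}\le N.\]
By Theorem \ref{Multilinear}, this type contributes at most
\[(6e)^{k_0}N^{\frac12-\frac1{140\log\log N}}\le\sqrt N\exp\Big(-\frac{\log N}{280\log\log N}\Big).\]
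Summing over the types completes the proof.
\end{proof}

\end{document}
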